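\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered,vlined]{algorithm2e}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hm}{\hat m}
\newcommand{\hS}{\hat\Sigma}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sd}{sd}

\title{Near-Optimal Convergence Rates for Block-Iterative Splitting in Finite Dimension}
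\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
A block-iterative splitting method minimizes a sum of $n$ convex functions by
processing only some of them at each step. We determine how much this freedom
is worth in $\R^d$ when $n$ is large and no smoothness, strong convexity or
error bound is assumed. Cutting-plane methods need $O(nd\log(1/\epsilon))$
calls to the individual functions. We give a randomized method that needs
$\tilde O(n\sqrt d\log(1/\epsilon))$ calls, plus a term polynomial in $d$ and
$\log(n/\epsilon)$, using either subgradient or proximal steps. We prove that
the leading term is optimal up to logarithmic factors among all randomized
methods, even for convex feasibility with exact projections. Finally, the gain
is particular to optimization: solving general monotone inclusions by forward
steps takes $\Omega(nd)$ calls.
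\end{abstract}

\section{Introduction}
Let $T_1,\ldots,T_n$ be maximal monotone operators on $\R^d$. Splitting methods
look for a point $z$ with
\begin{equation}\label{mono}
0\in\sum_{i=1}^n T_iz
\end{equation}
by processing the operators individually. The central special case is
\begin{equation}\label{opt}
\min_z F(z),\qquad F(z)=\sum_{i=1}^n f_i(z),
\end{equation}
in which $T_i=\partial f_i$ for closed proper convex functions $f_i$. It
includes empirical risk minimization and convex feasibility, where $n$ is often
far larger than $d$. We measure work in \emph{calls} to individual operators,
and refer to $n$ calls as an \emph{epoch}.

Projective splitting \cite{ES} can process each operator by a backward or a
forward step \cite{JEfwd}. It can also be run \emph{block-iteratively}, treating
some operators much more often than others \cite{CE}. Johnstone and Eckstein
\cite{JE} derived rates for the version that treats every operator in every
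iteration. They obtained an $O(1/k)$ rate for \eqref{opt}, and a linear rate
under strong monotonicity and cocoercivity, and they left block-iterative rates
open. Behind that problem lies a question about all splitting methods: how much
work can be saved by choosing which operators to process?

Without regularity assumptions, the standard route to high accuracy is to apply
a cutting-plane method to $F$. This takes $O(d\log(1/\epsilon))$ epochs, which is
optimal for a subgradient oracle when $n=1$ \cite{NY,Vaidya}. It makes no use of
the sum structure, yet to our knowledge no bound with a polynomially better
dependence on $d$ has been published for general convex $f_i$, however large $n$
is. We show that for large $n$ the right number of epochs is about
$\sqrt d\log(1/\epsilon)$.

\medskip
\noindent{\bf Contributions}
\medskip

\noindent
Let $\epsilon$ be the accuracy, normalized as in Section~\ref{secAss}, and put
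\[
\Lambda=\log(nd/\epsilon),\qquad \ell=\log(nd).
\]
\begin{enumerate}
\item We give a randomized polynomial-time method that solves \eqref{opt} with
\[
O\big(n\sqrt d\,\Lambda\log(nd\Lambda)\big)+\poly(d,\Lambda)
\]
calls (Theorem~\ref{thmUpper}). With backward steps it applies to arbitrary
closed proper convex functions that have a Kuhn--Tucker point
(Corollary~\ref{corProx}).
\item For $n\ge d$, we prove that every randomized method needs
\[
\Omega\Big(n\min\big\{\sqrt{d/\ell}\,\log(1/\epsilon),\ d/\ell\big\}\Big)
\]
calls (Theorem~\ref{thmLower}). This covers projective splitting with any rule
for choosing blocks and stepsizes. If $n$ exceeds a fixed polynomial in $d$ and
$e^{-\sqrt{d/\ell}}\le\epsilon\le1/(nd)$, the two bounds agree to within a factor
$O(\ell^{3/2})$.
\item For \eqref{mono}, we prove that $\Omega(nd)$ forward steps are needed,
already for affine operators and inverse polynomial accuracy
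(Theorem~\ref{thmMono}).
\end{enumerate}

The upper bound comes from smoothing a small random sample of the functions and
leaving the rest untouched. The smoothed sample defines a path of
$O(\sqrt d\,\Lambda)$ steps, with a probability distribution around each step.
Logarithmically many draws from that distribution show which of the other
functions are far from affine near the step. Lemmas~\ref{lemTransfer}
and~\ref{lemScreen} show that there are few such functions, so the step can be
computed from a small block.

The results have limits. The method is not a variant of projective splitting,
and it uses function values. The additive polynomial has high degree, so we make
no claim of practical efficiency, and we do not settle the complexity when $n$ is
comparable to $d$. Theorem~\ref{thmMono} does not cover backward steps.

Section~\ref{secPre} fixes the model and Section~\ref{secAlg} states the method.
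Section~\ref{secOld} adapts known path-following estimates, and
Section~\ref{secNew} proves the sampling lemmas. Section~\ref{secRate} derives
the rate. Sections~\ref{secLower} and~\ref{secMono} prove the two lower bounds.

\medskip
\noindent{\bf Comparison with earlier work}
\medskip

\noindent
Woodworth and Srebro \cite{WS} determined the dimension-free complexity of
\eqref{opt} for an oracle that returns values, subgradients and proximal points;
see \cite{Zhou} for dimension-free results on inclusions. Without regularity
these bounds are polynomial in $1/\epsilon$. At high accuracy, Dong et
al.~\cite{Dong} use $\tilde O(\sum_id_i)$ subgradient calls when $f_i$ depends on
$d_i$ variables, which is $\tilde O(nd)$ in general. Bounds that improve on $d$
passes are known for explicitly given problems, such as linear programs
\cite{LS,Ghadiri} and generalized linear models under growth conditions
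\cite{JLLS}. Here the $f_i$ are black boxes.

Several ingredients are borrowed. Drawing a random subproblem and then adding the
few terms that disagree with it is Clarkson's idea \cite{Clarkson}; his method
takes $O(d)$ passes over a set of constraints. A related use of uniform samples
appears in \cite{Cohen}. Our path comes from simulated annealing \cite{KV} and
the entropic barrier \cite{BE,AH}. We follow it by proximal Newton steps, as
Tran-Dinh, Sun and Lu \cite{TSL} do for a given barrier. The local model combines
the control variate of \cite{JZ} with importance sampling of Bregman divergences,
as in \cite{JLLS}. Theorem~\ref{thmLower} uses a chain of hidden directions
\cite{Nem} behind a convex set that plays the role of the ``wall'' of Bubeck et
al.~\cite{BJLLS}. Theorem~\ref{thmMono} uses Gaussian conditioning in the manner
of \cite{BHSW}.

\section{Mathematical Preliminaries}\label{secPre}
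\subsection{Notation and Basic Lemmas}
We write $B$ for the closed unit ball of $\R^d$ and $\|u\|_Q^2=\ip{u}{Qu}$. The
letters $c$ and $C$ denote positive absolute constants that may change from line
to line, and $\poly$ denotes a fixed polynomial. We use two groups of standard
results.

\begin{lemma}\label{lemLC}
Let $Y$ have density proportional to $e^{-\psi}$, where
$\psi:\R^d\to(-\infty,+\infty]$ is convex.
\begin{enumerate}
\item[(a)] \emph{\cite[Section 5]{LV07}} If $X$ is a real affine function of $Y$
with mean $0$ and variance $1$, then $\PP(X\ge0)\ge1/e$, the density of $X$ is at
most $1$, and $\E X^4\le C$.
\item[(b)] \emph{\cite{FMW}} $\E\psi(Y)\le\inf\psi+d$ and $\Var\psi(Y)\le d$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lemTools}
Both of the following can be done with polynomially many arithmetic operations.
\begin{enumerate}
\item[(a)] \emph{\cite{NY,GLS}} A convex function whose values on a given
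ellipsoid vary by at most $V$ can be minimized there to accuracy $\delta$ using
$O(d^2\log(2+V/\delta))$ values and subgradients.
\item[(b)] \emph{\cite{LV06,LV07}} If $\psi$ is convex and $\Gamma$-Lipschitz on
$B$, then $\poly(d,\log(2+\Gamma),1/\delta)$ evaluations of $\psi$ suffice to draw
a point within total variation distance $\delta$ of the density proportional to
$e^{-\psi}$ on $B$.
\end{enumerate}
\end{lemma}
\noindent In (b), the starting point and initial rounding required by the
samplers can be obtained from the ellipsoid method \cite{GLS}.

\subsection{Main Assumptions Regarding Problem (\ref{opt})}\label{secAss}
A \emph{forward call} to $f_i$ at $z$ returns $f_i(z)$ and a subgradient
$g_i(z)$, where $g_i$ is a fixed selection of $\partial f_i$. A \emph{backward
call} at $z$ with stepsize $\rho>0$ returns $x=\prox_{\rho f_i}(z)$ and $f_i(x)$.
A method may choose each index, point and stepsize using random bits and all
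earlier answers.

\begin{assumption}\label{assLip}
Each $f_i:\R^d\to\R$ is convex, and numbers $L,R>0$ are known such that
$\|g_i(z)\|\le L$ for all $i$ and all $z\in RB$.
\end{assumption}
\noindent For $0<\epsilon\le1/3$, an \emph{$\epsilon$-solution} is a point
$z\in RB$ with $F(z)\le\min_{RB}F+\epsilon LR$. Note that $F$ is a sum and not an
average. By rescaling, we take $L=R=1$ in Sections~\ref{secAlg}--\ref{secNew}.

\section{The Algorithm}\label{secAlg}
\subsection{The Smoothed Sample}
Put each index in a set $S$ independently with probability $q=n^{-1/3}$, and
write
\[
G=\sum_{i\in S}f_i,\qquad H=\sum_{i\notin S}f_i,\qquad
\psi_\theta=G+\ip{\theta}{\cdot}\quad(\theta\in\R^d).
\]
For $\mu>0$, let $\pi_{\theta,\mu}$ be the distribution on $B$ with density
proportional to $e^{-\psi_\theta/\mu}$. Sampling from it requires calls only to
the functions in $S$. We denote its mean and covariance by $m$ and $\Sigma$, and
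set
\[
\cE=\{y:\|y-m\|_{\Sigma^{-1}}\le1/10\}.
\]
The linear term $\ip{\theta}{\cdot}$ stands in for $H$. The method decreases
$\mu$ while keeping $(m,\theta)$ close to the graph of $\partial H$. Given a small
absolute constant $\eta>0$, we call $(\theta,\mu)$ \emph{centered} if
\begin{equation}\label{centered}
\|y-m\|_{\Sigma^{-1}}+\mu^{-1}\|w-\theta\|_\Sigma\le\eta
\quad\text{for some }y\in\R^d\text{ and }w\in\partial H(y).
\end{equation}

\subsection{Block-Iterative Annealing}
Each iteration of Algorithm~\ref{alg} estimates $m$ and $\Sigma$ by $\hm$ and
$\hS$. It then approximately minimizes
\[
P(y)=H(y)-\ip{\theta}{y}+\frac\mu2\|y-\hm\|^2_{\hS^{-1}}
\quad\text{over}\quad
\cB=\{y:\|y-\hm\|_{\hS^{-1}}\le1/40\}.
\]
To do so cheaply it uses the nonnegative convex functions
\[
D_i(y;x)=f_i(y)-f_i(x)-\ip{g_i(x)}{y-x},\qquad D_i(y)=D_i(y;\hm).
\]
Given a random block $I$ that contains each $i\notin S$ with probability $p_i$,
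let $\hat P$ be $P$ with $H$ replaced by
\[
\hat H(y)=\sum_{i\notin S}\big(f_i(\hm)+\ip{g_i(\hm)}{y-\hm}\big)
+\sum_{i\in I}\frac{D_i(y)}{p_i}.
\]
Only line~\ref{lineScreen} makes full passes over the functions.

\begin{algorithm}[ht]
\DontPrintSemicolon
Draw $S$ and set $\theta_0=0$\;
\For{$k=0,1,\ldots,K$, writing $(\theta,\mu)=(\theta_k,\mu_k)$,}{
Compute the empirical mean and covariance $\hS$ of $N_0$ draws from
$\pi_{\theta,\mu}$, and round the mean to a point $\hm\in\cN$\label{lineEst}\;
Draw fresh points $Y_1,\ldots,Y_J$ from $\pi_{\theta,\mu}$\;
For each $i\notin S$, call $f_i$ at $\hm,Y_1,\ldots,Y_J$ and set
$\tau_i=\max_jD_i(Y_j)/\mu$\label{lineScreen}\;
Set $W=1+\sum_{i\notin S}\min\{\tau_i,1\}$ and $p_i=\min\{1,MW\tau_i\}$\;
Put each $i\notin S$ in $I$ independently with probability $p_i$\;
Find $z_k\in\cB$ with $\hat P(z_k)\le\min_{\cB}\hat P+\eta^4\mu/3$\label{lineSolve}\;
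$\theta_{k+1}=\theta-\mu\hS^{-1}(z_k-\hm)$\;
}
\Return $z_K$
\caption{Algorithm for solving \eqref{opt}.}\label{alg}
\end{algorithm}

\subsection{Conditions on the Errors and the Parameters}
The constant $\eta$ is fixed in Lemma~\ref{lemStep}. Set
\[
\mu_k=\frac n\eta\Big(1+\frac{\eta^2}{\sqrt{d+1}}\Big)^{-k},
\]
and let $K$ be the least integer with $9d\mu_K\le\epsilon$. Then
$\Lambda\le K=O(\sqrt d\,\Lambda)$. With $C$ large enough in terms of $\eta$, set
\[
\beta=\frac1{100(K+1)},\qquad J=\lceil4\log(n/\beta)\rceil,\qquad
M=CdK,\qquad N_0=\lceil Cd^2K\rceil.
\]
The grid in line~\ref{lineEst} is
\[
\cN=B\cap\frac{\Delta}{\sqrt d}\mathbb Z^d,\qquad\text{where}\quad
\Delta=\min\Big\{\frac{\eta^2}{2(6d\,2^K)^{1/2}},\ \frac{\mu_K}{n}\Big\}.
\]
Rounding coordinates toward zero takes a point of $B$ to a point of $\cN$ within
distance $\Delta$, and $\log|\cN|=O(dK)$. We will show that, with high
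probability, the estimates satisfy
\begin{equation}\label{est}
\|\hm-m\|_{\Sigma^{-1}}\le\eta^2,\qquad
(1-\eta)\Sigma\preceq\hS\preceq(1+\eta)\Sigma.
\end{equation}
For small $\eta$, \eqref{est} implies that $\cB$, dilated by a factor of two about
its center, lies in $\cE$.

\section{Results Similar to \cite{BV,BE,TSL}}\label{secOld}
The first lemma is a form of the robust Gr\"unbaum inequality used in \cite{BV}.

\begin{lemma}\label{lemHalf}
Let $Y\sim\pi_{\theta,\mu}$ and $y\in\cE$. Every convex $D:\R^d\to\R$ satisfies
$\PP(D(Y)\ge D(y))\ge1/4$. Consequently,
\begin{equation}\label{level}
y\in B\qquad\text{and}\qquad\psi_\theta(y)\le\min_B\psi_\theta+4d\mu.
\end{equation}
\end{lemma}
\begin{proof}
Take $g\in\partial D(y)$. If $g=0$, the first claim is trivial. Otherwise let
$X=\ip{g}{Y-m}/\|g\|_\Sigma$. On the event $X\ge1/10$ we have
$\ip{g}{Y-y}\ge0$, and hence $D(Y)\ge D(y)$. By Lemma~\ref{lemLC}(a), this event
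has probability at least $1/e-1/10>1/4$. The choice $D=\dist(\cdot,B)$ gives
$y\in B$. The choice $D=\psi_\theta-\min_B\psi_\theta$ gives
$D(y)\le4\E D(Y)\le4d\mu$, by Lemma~\ref{lemLC}(b).
\end{proof}

The next lemma expresses the self-concordance of the log-Laplace transform
\cite{BE}.

\begin{lemma}\label{lemPert}
Let $\mu'=\mu/(1+s)$ with $s\ge0$, and put $a=\|\theta'-\theta\|_\Sigma/\mu$ and
$b=s\sqrt{d+1}$. If $a+b\le c$, then the mean $m'$ and covariance $\Sigma'$ of
$\pi_{\theta',\mu'}$ satisfy
\[
\tfrac12\Sigma\preceq\Sigma'\preceq2\Sigma,\qquad
\big\|m'-m+\mu^{-1}\Sigma(\theta'-\theta)\big\|_{\Sigma^{-1}}\le C(a^2+b).
\]
\end{lemma}
\begin{proof}
Let $\omega=(\theta,1)/\mu$ and $\omega'=(\theta',1)/\mu'$. For $r\in[0,1]$,
consider the log-concave distribution on $\{(y,t):y\in B,\ t\ge G(y)\}$ with
density proportional to $\exp(-\ip{\omega+r(\omega'-\omega)}{(y,t)})$. We mark its
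moments with a subscript $r$. Its $y$-marginal is $\pi_{\theta,\mu}$ at $r=0$ and
$\pi_{\theta',\mu'}$ at $r=1$. Put
\begin{equation}\label{Z}
Z=\ip{\omega'-\omega}{(y,t)}
=s\ip{\omega}{(y,t)}+(1+s)\mu^{-1}\ip{\theta'-\theta}{y}.
\end{equation}
By Lemma~\ref{lemLC}(b) in dimension $d+1$, the first term on the right has
standard deviation at most $b$ when $r=0$. Thus $\sd_0Z\le2(a+b)$.

For linear functions $X,X'$ of $(y,t)$, differentiation under the integral gives
$\frac{d}{dr}\E_rX=-\Cov_r(X,Z)$. It also shows that $-\frac d{dr}\Cov_r(X,X')$
is the joint central third moment of $X,X',Z$. H\"older's inequality and
Lemma~\ref{lemLC}(a) therefore give
\begin{equation}\label{third}
\Big|\frac d{dr}\Cov_r(X,X')\Big|\le C\,\sd_rX\,\sd_rX'\,\sd_rZ.
\end{equation}
With $X=X'=Z$, this shows that $\sd_rZ\le4(a+b)$ on $[0,1]$ if $c$ is small. With
$X=X'=\ip uy$, it then shows that $|\frac d{dr}\log\Var_rX|\le C(a+b)$, which
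proves the first claim. Finally, take $X=\ip uy$ and $X'=Z$. Taylor's formula,
\eqref{third} and \eqref{Z} give
\begin{align*}
\ip{u}{m'-m}&=-\Cov_0(X,Z)+O\big((a+b)^2\big)\|u\|_\Sigma\\
&=-\mu^{-1}\ip{u}{\Sigma(\theta'-\theta)}+O(a^2+b)\|u\|_\Sigma .
\end{align*}
As $u$ is arbitrary, the second claim follows.
\end{proof}

We can now analyze one inexact proximal Newton step, in the spirit of \cite{TSL}.
No regularity of $H$ is needed.

\begin{lemma}\label{lemStep}
The following holds if the absolute constant $\eta$ is small enough. Suppose that
$(\theta,\mu)$ is centered, that \eqref{est} holds, and that $z\in\cB$ satisfies
$P(z)\le\min_{\cB}P+\eta^4\mu$. Put
\[
\theta'=\theta-\mu\hS^{-1}(z-\hm),\qquad \mu'=\mu\big/\big(1+\eta^2/\sqrt{d+1}\big).
\]
Then $(\theta',\mu')$ is centered, $\Sigma'\succeq\Sigma/2$, and
$\|\theta'-\theta\|_\Sigma\le\mu$. Moreover, $z\in B$ and
$F(z)\le\min_BF+9d\mu$.
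\end{lemma}
\begin{proof}
In this proof, implied constants do not depend on $\eta$. We measure points in
$\|\cdot\|_{\Sigma^{-1}}$ and subgradients in $\mu^{-1}\|\cdot\|_\Sigma$. Replacing
$\Sigma$ by $\hS$ changes these norms by a factor $1+O(\eta)$.

Let $y^+$ minimize $P$ over $\R^d$, so that
$w^+=\theta-\mu\hS^{-1}(y^+-\hm)\in\partial H(y^+)$. Take $(y,w)$ from
\eqref{centered}. The monotonicity inequality $\ip{y^+-y}{w^+-w}\ge0$ reads
\[
\|y^+-y\|_{\hS^{-1}}^2\le\ip{y^+-y}{\mu^{-1}(\theta-w)+\hS^{-1}(\hm-y)}.
\]
Hence $y^+-y=O(\eta)$ and $y^+-\hm=O(\eta)$, and in particular $y^+\in\cB$. Strong
convexity of $P$ now gives $z-y^+=O(\eta^2)$. It follows that
$\theta'-w^+=O(\eta^2)$ and $\theta'-\theta=O(\eta)$. Lemma~\ref{lemPert} applies
with $a=O(\eta)$ and $b=\eta^2$, and yields $\Sigma/2\preceq\Sigma'\preceq2\Sigma$
and
\[
m'=m+\Sigma\hS^{-1}(z-\hm)+O(\eta^2)=z+O(\eta^2)=y^++O(\eta^2).
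\]
So the pair $(y^+,w^+)$ satisfies \eqref{centered} for $(\theta',\mu')$, with
left-hand side $O(\eta^2)\le\eta$.

It remains to bound $F(z)$. Since $\cB\subseteq\cE$, both $z$ and $y^+$ lie in
$B$. By Lemma~\ref{lemPert}, the mean of $\pi_{w^+,\mu}$ is within $O(\eta)$ of
$y^+$, and its covariance is at least $\Sigma/2$. We may therefore apply
\eqref{level} to $\pi_{w^+,\mu}$ at $y^+$. With the subgradient inequality for $H$,
this gives
\[
F(y^+)-F(x)\le\psi_{w^+}(y^+)-\psi_{w^+}(x)\le4d\mu\qquad(x\in B).
\]
Applying \eqref{level} to $\pi_{\theta,\mu}$ at $z$ gives
\[
F(z)-F(y^+)\le\big[\psi_\theta(z)-\psi_\theta(y^+)\big]+\big[P(z)-P(y^+)\big]
+\frac\mu2\|y^+-\hm\|_{\hS^{-1}}^2\le4d\mu+\mu .
\]
Adding the last two bounds completes the proof.
\end{proof}

\section{New Lemmas Needed to Bound the Block Size}\label{secNew}
From here on $\eta$ is fixed. The first lemma says that wherever the sampled
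functions are nearly affine, so are most of the others. It holds at all points
simultaneously, so it applies to points chosen with knowledge of $S$.

\begin{lemma}\label{lemTransfer}
With probability at least $0.99$ over $S$, for all $k\le K$, $x\in\cN$ and
$y\in B$,
\begin{equation}\label{transfer}
\sum_{i=1}^n\min\Big\{\frac{D_i(y;x)}{\mu_k},1\Big\}
\le\frac2q\Big(\sum_{i\in S}\frac{D_i(y;x)}{\mu_k}+CdK\Big).
\end{equation}
\end{lemma}
\begin{proof}
Fix $k$ and $x,y\in\cN$, and let $\xi_i\in[0,1]$ be the $i$th term on the left.
These numbers do not depend on $S$. Since $1-e^{-\xi}\ge\xi/2$ on $[0,1]$,
\[
\E\exp\Big(-\sum_{i\in S}\xi_i\Big)=\prod_{i=1}^n\big(1-q(1-e^{-\xi_i})\big)
\le\exp\Big(-\frac q2\sum_{i=1}^n\xi_i\Big).
\]
By Markov's inequality, $\frac q2\sum_i\xi_i\le\sum_{i\in S}\xi_i+t$ except with
probability $e^{-t}$. Take $t=\log(|\cN|^2/\beta)=O(dK)$ and a union bound over
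$k,x,y$. Each $D_i(\cdot\,;x)$ is $2$-Lipschitz on $B$. Rounding a general
$y\in B$ to $\cN$ thus changes each sum in \eqref{transfer} by at most
$2n\Delta/\mu_K\le2$, which is absorbed in $CdK$.
\end{proof}

In the next two lemmas we fix an iteration, condition on everything up to and
including line~\ref{lineEst}, and take $Y_1,\ldots,Y_J$ to be exact independent
draws.

\begin{lemma}\label{lemScreen}
Suppose \eqref{est} and \eqref{transfer} hold. With probability at least
$1-2\beta$,
\begin{align}
\max_{\cE}D_i&\le\mu\tau_i\quad\text{for all }i\notin S,\label{tau}\\
W&\le CdJK/q.\label{W}
\end{align}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lemHalf} to $D_i$ at its maximizer over $\cE$. This shows that
\eqref{tau} fails for a given $i$ with probability at most
$(3/4)^J\le\beta/n$.

For \eqref{W}, note that $g=\theta+\sum_{i\in S}g_i(\hm)$ is a subgradient of
$\psi_\theta$ at $\hm$. Hence, for $Y\sim\pi_{\theta,\mu}$,
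\begin{align*}
\E\sum_{i\in S}D_i(Y)&=\E\psi_\theta(Y)-\psi_\theta(\hm)+\ip{g}{\hm-m}\\
&\le\big[\E\psi_\theta(Y)-\psi_\theta(\hm)\big]
+\big[\psi_\theta(2\hm-m)-\psi_\theta(\hm)\big]\le d\mu+4d\mu.
\end{align*}
The last step uses $\hm\in B$, Lemma~\ref{lemLC}(b), and \eqref{level} at the
point $2\hm-m\in\cE$. By Markov's inequality,
$\sum_j\sum_{i\in S}D_i(Y_j)/\mu\le5dJ/\beta$ with probability at least
$1-\beta$. Since $\min\{\tau_i,1\}\le\sum_j\min\{D_i(Y_j)/\mu,1\}$, summing
\eqref{transfer} over $y=Y_1,\ldots,Y_J$ with $x=\hm$ gives \eqref{W}.
\end{proof}

\begin{lemma}\label{lemModel}
Suppose \eqref{est} and \eqref{tau} hold. With probability at least $1-2\beta$
over $I$,
\[
\max_{\cB}|\hat P-P|\le\eta^4\mu/3\qquad\text{and}\qquad|I|\le MW^2/\beta.
\]
\end{lemma}
\begin{proof}
Since $p_i\le MW\min\{\tau_i,1\}$, we have $\E|I|\le MW^2$. So the second bound
fails with probability at most $\beta$.

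Indices with $p_i=1$ contribute no error. Neither do those with $p_i=0$, since for
them $D_i=0$ on $\cE$. Let $U$ be the set of remaining indices outside $S$. On
$\cE$,
\begin{equation}\label{diff}
\hat P-P=\sum_{i\in U\cap I}\frac{D_i}{p_i}-\sum_{i\in U}D_i.
\end{equation}
For $i\in U$ we have $\tau_i<1$ and, by \eqref{tau}, $0\le D_i/p_i\le\mu/(MW)$ on
$\cE$. At a fixed point of $\cE$, \eqref{diff} is therefore a sum of independent
centered variables bounded by $\mu/M$. Its variance is at most
\[
\sum_{i\in U}\frac{D_i^2}{p_i}\le\frac{\mu^2}{MW}\sum_{i\in U}\tau_i
\le\frac{\mu^2}M .
\]
By Bernstein's inequality, its absolute value exceeds $\eta^4\mu/6$ with
probability at most $2e^{-c\eta^8M}$.

Both sums in \eqref{diff} are convex and take values in $[0,n\mu]$ on $\cE$, which
contains the twofold dilation of $\cB$. They are thus $40n\mu$-Lipschitz on $\cB$
in the norm $\|\cdot\|_{\hS^{-1}}$. It suffices to control \eqref{diff} on a net
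of $\cB$ with mesh $\eta^4/(480n)$, and such a net needs at most $(Cn/\eta^4)^d$
points. By the choice of $M$, the union bound over the net is at most $\beta$.
\end{proof}

\section{Function Value Convergence Rate}\label{secRate}
\subsection{Main Result}
\begin{theorem}\label{thmUpper}
Suppose Assumption~\ref{assLip} holds, and implement Algorithm~\ref{alg} with the
procedures of Lemma~\ref{lemTools}. With probability at least $9/10$, it returns
an $\epsilon$-solution after
\begin{equation}\label{bound}
O\big(n\sqrt d\,\Lambda\log(nd\Lambda)\big)+\poly(d,\Lambda),
\qquad\Lambda=\log(nd/\epsilon),
\end{equation}
forward calls and $\poly(n,d,\Lambda)$ arithmetic operations.
\end{theorem}
\begin{proof}
Rescale so that $L=R=1$, and assume at first that all draws are exact.

\medskip\noindent\underline{Part 1: Initialization}\medskip

\noindent
Write $\Sigma_k$ for the covariance at iteration $k$. We have $\Sigma_0\preceq I$.
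Taking $y=m$ and $w=\sum_{i\notin S}g_i(m)$ in \eqref{centered} shows that
$(\theta_0,\mu_0)=(0,n/\eta)$ is centered. The density of $\pi_{0,\mu_0}$ is at
least $e^{-2\eta}$ times the uniform density on $B$, whose covariance is
$I/(d+2)$. Hence $\Sigma_0\succeq I/(6d)$.

\medskip\noindent\underline{Part 2: The induction}\medskip

\noindent
With probability at least $0.98$, both \eqref{transfer} and $|S|\le100qn$ hold.
Suppose also that $(\theta_k,\mu_k)$ is centered and that
$\Sigma_k\succeq2^{-k}I/(6d)$.

Consider line~\ref{lineEst} in coordinates with $m=0$ and $\Sigma=I$. The empirical
mean has expected squared norm $d/N_0$. By Lemma~\ref{lemLC}(a), the empirical
second-moment matrix has expected squared Frobenius error at most $Cd^2/N_0$.
Rounding moves the mean by at most $\Delta(6d\,2^k)^{1/2}\le\eta^2/2$. Markov's
inequality thus gives \eqref{est} with probability at least $1-\beta$.

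Except with a further probability $4\beta$, the conclusions of
Lemmas~\ref{lemScreen} and~\ref{lemModel} hold. They give
\begin{equation}\label{size}
P(z_k)\le\min_{\cB}P+\eta^4\mu_k,\qquad |I|\le Cd^3J^2K^4/q^2 .
\end{equation}
Lemma~\ref{lemStep} then carries the hypotheses to $k+1$. It also gives
$\|\theta_{k+1}-\theta_k\|\le\mu_0(6d\,2^K)^{1/2}$. The total failure probability
is at most $0.02+5(K+1)\beta=0.07$. If there is no failure, then
$F(z_K)\le\min_BF+9d\mu_K\le\min_BF+\epsilon$.

\medskip\noindent\underline{Part 3: The number of calls}\medskip

\noindent
The algorithm uses $Q=(K+1)(N_0+J)=\poly(d,\Lambda)$ draws. Generate each to total
variation accuracy $1/(100Q)$. The resulting run can be coupled to agree with the
exact run except with probability $0.01$.

Absent failure, Part 2 gives $\log(2+(n+\|\theta_k\|)/\mu_k)=O(K)$. This bounds the
logarithm of the Lipschitz constant of $\psi_{\theta_k}/\mu_k$, and that of the
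variation of $\hat P/\mu_k$ on $\cB$. By Lemma~\ref{lemTools}, a draw costs
$|S|\poly(d,\Lambda)$ calls and line~\ref{lineSolve} costs $|I|\poly(d,\Lambda)$
calls. Line~\ref{lineScreen} costs at most $(J+1)n$ calls. With $q=n^{-1/3}$ and
\eqref{size}, the total is at most
\[
(K+1)(J+1)n+n^{2/3}\poly(d,\Lambda).
\]
Since $n^{2/3}a\le n+a^3$ for all $a\ge0$, this proves \eqref{bound}. Every step
uses polynomially many arithmetic operations.
\end{proof}

Stopping the algorithm when it exceeds its budget makes \eqref{bound} a worst-case
bound on the number of calls.

\subsection{Backward Steps and Extended-Valued Functions}
With backward steps, no Lipschitz assumption is needed. The two error measures
below are of the kind for which \cite{JE} proves an $O(1/k)$ rate.

\begin{corollary}\label{corProx}
Let $f_1,\ldots,f_n$ be closed, proper and convex. Suppose that, for known
$L,R>0$, there exist $z^*$ and $w_i^*\in\partial f_i(z^*)$ with $\sum_iw_i^*=0$,
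$\|z^*\|\le R$ and $\|w_i^*\|\le L$. Then the number of backward calls in
\eqref{bound} suffices to find, with probability at least $9/10$, points
$z,x_1,\ldots,x_n$ such that
\[
\Big|\sum_{i=1}^nf_i(x_i)-F(z^*)\Big|\le\epsilon LR,\qquad
\sum_{i=1}^n\|x_i-z\|^2\le\frac{\epsilon^2R^2}n .
\]
\end{corollary}
\begin{proof}
Let $\rho=\epsilon R/(4nL)$. A backward call at $z$ returns
$x_i=\prox_{\rho f_i}(z)$. It therefore gives the value
$f_i(x_i)+\|x_i-z\|^2/(2\rho)$ and the gradient of the Moreau envelope
$f_i^\rho\le f_i$. This gradient is $\rho^{-1}$-Lipschitz and equals $w_i^*$ at
$z^*+\rho w_i^*$, so its norm on $RB$ is at most $2L+2R/\rho\le10nL/\epsilon$.
Theorem~\ref{thmUpper}, applied to the envelopes with accuracy $\epsilon^2/(10n)$,
yields $z$ with $\sum_if_i^\rho(z)\le F(z^*)+\epsilon LR$. One more epoch gives the
corresponding points $x_i$.

Define $s\ge0$ by $\sum_i\|x_i-z\|^2=s^2\epsilon^2R^2/n$. The subgradient
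inequality and $\sum_iw_i^*=0$ give
\[
-s\,\epsilon LR\le\sum_i\ip{w_i^*}{x_i-z}\le\sum_if_i(x_i)-F(z^*)
\le(1-2s^2)\,\epsilon LR .
\]
Thus $s\le1$, and both claims follow.
\end{proof}

\section{A Nearly Matching Lower Bound}\label{secLower}
\begin{theorem}\label{thmLower}
Let $\ell=\log(nd)$, $n\ge d\ge C\ell$ and $0<\epsilon\le d^{-2}$. Suppose a
randomized method, using forward and backward calls, finds an $\epsilon$-solution
with probability at least $1/2$ on every problem satisfying
Assumption~\ref{assLip}. Then its worst-case number of calls is at least
\[
c\,n\min\big\{\sqrt{d/\ell}\,\log(1/\epsilon),\ d/\ell\big\}.
\]
This holds even if each $f_i$ is the distance to a convex set $\cC_i$, the sets
have a common point in $RB$, and each call returns the projection onto $\cC_i$.
\end{theorem}

The projection of $z$ onto $\cC_i$ determines the answer to a forward or backward
call at $z$, if we select the subgradient $0$ on $\cC_i$. So we consider only
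projections. Almost all the sets in our instance coincide. The exceptional sets
can be recognized only one after another, and locating each takes about $n$ calls.

\subsection{The Sets}
Put
\[
\alpha=4\sqrt{\ell/d},\qquad\delta=5\alpha,\qquad
N=\Big\lfloor\min\Big\{\frac1{4\delta^2},\frac{\log(1/\epsilon)}{24\delta}\Big\}\Big\rfloor .
\]
For $C$ large, $\delta\le1/24$ and $1\le N\le d/4$. Let $v_1,\ldots,v_N$ be
orthonormal. Write $x_s=\ip{x}{v_s}$ for $s\ge1$, with the convention $x_0=1$. For
$0\le s\le N$ define
\[
a_s=(1+\delta)^{-s},\qquad b^s=\sum_{j=1}^sa_jv_j,\qquad
u_s(x)=1-\delta\sum_{j=1}^sx_j .
\]
Let $\cC^t$ be the convex hull of the balls $b^s+a_sB$ with $0\le s\le t$. For
$0\le s<N$, let
\[
h_s(x)=x_s-x_{s+1}-\frac{\delta}{1+\delta}u_s(x),\qquad H_s=\{x:h_s(x)\le0\}.
\]
Since $a_{s-1}-a_s=\delta a_s$, we have $u_s(b^t)=a_{\min\{s,t\}}$, and so
$h_s(b^t)=0$ whenever $s<t$. Since $\delta\sqrt N\le1/2$, each $u_s$ is
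$\frac12$-Lipschitz and each $h_s$ is $2$-Lipschitz.

Given distinct indices $i_0,\ldots,i_{N-1}$, put
\[
\cC_{i_s}=\cC^N\cap H_s,\qquad \cC_i=\cC^N\ \text{ for all other }i.
\]
All these sets contain $b^N$. The functions $f_i=\dist(\cdot,\cC_i)$ satisfy
Assumption~\ref{assLip} with $L=1$ and $R=\sqrt N$, and $\min_{RB}F=0$. Other
values of $L$ and $R$ follow by scaling.

Call $z$ \emph{$t$-typical} if $|z_s|\le\alpha\|z^\perp\|$ for all $s>t$, where
$z^\perp$ is the component of $z$ orthogonal to $v_1,\ldots,v_t$.

\begin{lemma}\label{lemTyp}
Let $t<N$, let $z$ be $t$-typical, and let $x=\proj_{\cC^t}z$. Then:
\begin{enumerate}
\item[(a)] $\proj_{\cC^N}z=x$, and $x\in H_s$ for $t<s<N$.
\item[(b)] $\proj_{\cC^N\cap H_s}z=\proj_{\cC^t\cap H_s}z$ for $s<t$.
\item[(c)] $\max_i\dist(z,\cC_i)\ge e^{-3\delta N}/(8N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $\cC^t$ is the union of the balls $b+rB$, where $(b,r)$ ranges over the
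convex combinations of the pairs $(b^s,a_s)$ with $s\le t$. Choose such a ball
containing $x$. Then $x$ is also the projection of $z$ onto this ball, so $x-b$ and
$p=z-x$ are nonnegative multiples of $z-b$. Since $b$ lies in the span of
$v_1,\ldots,v_t$, typicality gives
\begin{equation}\label{small}
|x_s|\le\alpha r,\qquad|\ip p{v_s}|\le\alpha\|p\|\qquad(s>t).
\end{equation}
Also $u_s(b)=r$ for $s\ge t$, so
\begin{equation}\label{ulow}
u_s(x)\ge r/2\qquad(s\ge t).
\end{equation}

(a) The maximum of $\ip p\cdot$ over $b^s+a_sB$ is $\ip p{b^s}+a_s\|p\|$. For
$s>t$, passing from $s-1$ to $s$ changes it by
$a_s(\ip p{v_s}-\delta\|p\|)\le0$. Hence $x$ maximizes $\ip p\cdot$ over $\cC^N$ as
well as over $\cC^t$, which means that $x=\proj_{\cC^N}z$. For $s>t$,
\eqref{small} and \eqref{ulow} give
$h_s(x)\le2\alpha r-\delta r/(2+2\delta)\le0$.

(b) The point $b^t$ is interior to $\cC^t$ and $h_s(b^t)=0$, so Slater's condition
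holds. Thus $x'=\proj_{\cC^t\cap H_s}z$ equals $\proj_{\cC^t}(z-\nu\nabla h_s)$ for
some $\nu\ge0$ with $\nu h_s(x')=0$. The vector $\nabla h_s$ lies in the span of
$v_1,\ldots,v_t$, so $z-\nu\nabla h_s$ is $t$-typical. By (a),
$x'=\proj_{\cC^N}(z-\nu\nabla h_s)$. So $x'$ satisfies the optimality conditions
for projecting $z$ onto $\cC^N\cap H_s$.

(c) Let $\gamma=e^{-3\delta N}/(4N)$, and suppose that $h_s(x)\le\gamma$ for all
$s\le t$. Put $e_s=a_s-x_s$ and $w_s=u_s(x)-a_s$. Then $e_0=w_0=0$, and for
$s\le t$,
\[
e_{s+1}\le e_s+\frac\delta{1+\delta}w_s+\gamma,\qquad w_{s+1}=w_s+\delta e_{s+1}.
\]
So $\kappa_s=\max\{e_s,w_s,0\}$ satisfies
$\kappa_{s+1}\le(1+2\delta)\kappa_s+\gamma$. It follows that
$\kappa_{t+1}\le N\gamma e^{2\delta N}\le a_{t+1}/4$. Now \eqref{small} and
\eqref{ulow} give
\[
\tfrac34a_{t+1}\le x_{t+1}\le\alpha r\le2\alpha u_{t+1}(x)\le\tfrac52\alpha\,a_{t+1},
\]
which is false. Hence $h_s(x)>\gamma$ for some $s$, and
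$\dist(x,\cC_{i_s})\ge\gamma/2$. Since $x=\proj_{\cC^N}z$ and
$\cC_{i_s}\subseteq\cC^N$, we have $\dist(z,\cC_{i_s})\ge\dist(x,\cC_{i_s})$.
\end{proof}

\subsection{Proof of Theorem \ref{thmLower}}
Choose the orthonormal vectors and the distinct indices uniformly and
independently at random. By conditioning on the random bits, it suffices to show
that a deterministic method making at most $nN/32$ calls succeeds with probability
less than $1/2$.

We first run the method against a simplified oracle. This oracle keeps a level
$t$, initially $0$. On a call to $\cC_i$ at $z$, it first increases $t$ by one if
$i=i_t$, and stops if $t$ has reached $N$. Then, with the updated $t$, it returns
$\proj_{\cC^t\cap H_s}z$ if $i=i_s$ for some $s<t$, and $\proj_{\cC^t}z$ otherwise.

The answers up to level $t$ do not depend on $v_{t+1},\ldots,v_N$. Condition on the
indices, the history, and $v_1,\ldots,v_t$. Each later vector is then uniform on
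the unit sphere of a subspace of dimension at least $d/2$. By concentration on the
sphere, a queried point fails to be $t$-typical with probability at most
$2Ne^{-d\alpha^2/4}=2N(nd)^{-4}$. The same holds for the output. So, except with
probability less than $1/10$, every one of these points is typical at its level.

The answers given before level $t$ ends do not depend on $i_t$. Given
$i_0,\ldots,i_{t-1}$, this index is uniform on at least $n/2$ values. Level $t$
therefore ends within $n/16$ calls with probability at most $1/8$. To reach level
$N$ in $nN/32$ calls, at least $N/2$ levels must end that quickly. By Markov's
inequality this has probability at most $1/4$.

Thus, with probability greater than $1/2$, the level stays below $N$ and all points
are typical. In that case Lemma~\ref{lemTyp}(a)--(b) shows that every simplified
answer is the true answer, so the true run is the same. Since $8N^{3/2}\le d^{3/2}
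\le\epsilon^{-3/4}$, Lemma~\ref{lemTyp}(c) shows that the output $z$ satisfies
\[
\frac{F(z)}{LR}\ge\frac{e^{-3\delta N}}{8N^{3/2}}
\ge\epsilon^{1/8}\epsilon^{3/4}>\epsilon .
\]
Hence $z$ is not an $\epsilon$-solution.\hfill$\square$

\section{General Monotone Inclusions}\label{secMono}
Lemma~\ref{lemModel} works because a nonnegative quantity, $D_i$, accounts for all
that is unknown about $f_i$ near $\hm$. A monotone operator can also have a skew
linear part, which contributes nothing to $\ip{T_ix-T_iy}{x-y}$. This section
shows that the obstacle is real. Here a forward call returns $T_iz$.

\begin{theorem}\label{thmMono}
Let $d\ge C$ be even. Consider instances of \eqref{mono} in which each $T_i$ is
affine, monotone and $L$-Lipschitz, and a solution lies in $RB$. Suppose a
randomized method, using forward calls, finds on every such instance a point $z$
with $\|\sum_iT_iz\|\le(nd)^{-4}LR$, with probability at least $1/2$. Then its
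worst-case number of calls is at least $c\,nd$.
\end{theorem}

We need a lower bound for a single matrix, close to that of \cite{BHSW}. A Gaussian
matrix is one with independent standard normal entries.

\begin{lemma}\label{lemMat}
There is an absolute $c_0>0$ such that the following holds for large $m$. Let $A$
be an $m\times(m+1)$ Gaussian matrix. A method making at most $c_0m$ products with
$A$ or $A^\top$ finds $u$ with $\|u\|\ge1$ and $\|Au\|\le c_0/\sqrt m$ with
probability at most $1/100$.
\end{lemma}
\begin{proof}
Treat the output as one more query. We maintain subspaces $E\subseteq\R^{m+1}$ and
$V\subseteq\R^m$ that contain all queried vectors and satisfy $AE\subseteq V$. For
each vector $f$ of an orthonormal basis of $V$ we reveal the \emph{row} $A^\top f$.
This information answers all queries. Conditionally on it, the block of $A$ from
$E^\perp$ to $V^\perp$ is Gaussian. A query outside the current subspace is handled
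as follows.
\begin{itemize}
\item For a product with $A^\top$, add to $V$ the normalized component $f$ of the
query in $V^\perp$. The new row is a standard Gaussian vector in $E^\perp$.
\item For a product with $A$, add to $E$ the normalized component $e$ of the query
in $E^\perp$. The component of $Ae$ in $V^\perp$ is $\chi f$, where $\chi^2$ is
chi-square with $m-\dim V$ degrees of freedom and $f$ is an independent uniform
unit vector. Add $f$ to $V$. The new row is $\chi e$ plus a standard Gaussian vector
in the new $E^\perp$.
\end{itemize}
The method can generate the uniform vectors $f$ itself. It then interacts only with
a source of rows, and $\|Au\|^2$ is the sum of the squared inner products of $u$
with the rows received.

Now let the same procedure supply the rows from an $(m+1)\times(m+1)$ Gaussian
matrix $A'$, using any new unit vector $f$ in the first case. The only change is
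that each $\chi^2$ has one more degree of freedom. The relative entropy between
chi-square laws with $r$ and $r+1$ degrees of freedom is a Bregman divergence of
$\log\Gamma$ between $r/2$ and $(r+1)/2$, so it is $O(1/r)$. By the chain rule and
Pinsker's inequality, the two interactions differ by $O(\sqrt{c_0})$ in total
variation. In the second, the sum of squares equals
$\|A'u\|^2\ge\sigma_{\min}(A')^2$. Finally,
$\PP(\sigma_{\min}(A')\le c_0/\sqrt m)=O(c_0)$ by \cite{SST}. It remains to take
$c_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMono}]
Let $d=2m$ and $\sigma=100(m+1)$. Let $A,Z_1,\ldots,Z_n$ be independent
$m\times(m+1)$ Gaussian matrices, and put
\[
A_i=\frac An+\sigma\Big(Z_i-\frac1n\sum_{j=1}^nZ_j\Big),\qquad
T_i(u,v)=\big(\bar A_i^\top v,\ -A_i(u,1)\big),
\]
where $u,v\in\R^m$ and a bar removes the last column. Each $T_i$ has a skew linear
part and is thus monotone. Since $\sum_iA_i=A$, we have
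$\|\sum_iT_i(u,v)\|\ge\|A(u,1)\|$.

By Markov's inequality and the singular value bound of \cite{SST}, with probability
at least $9/10$ the instance is admissible for $L=C\sqrt n\,m^2$ and $R=Cm$. For
large $d$, $(nd)^{-4}LR\le c_0/\sqrt m$. The method's output therefore satisfies
$\|A(u,1)\|\le c_0/\sqrt m$ with probability at least $9/20$. Call this event
\emph{success}.

Fix an index $j$. The matrices $(A_i)_{i\ne j}$ are the ones obtained with $A=0$
after replacing $Z_j$ by $Z_j-A/\sigma$. By Pinsker's inequality, the joint law of
$A$ and $(A_i)_{i\ne j}$ is within total variation distance
$\E\|A\|_F/(2\sigma)\le1/200$ of a law under which they are independent. Under the
latter law, calls to $T_i$ with $i\neq j$ need no access to $A$. As
$A_j=A-\sum_{i\ne j}A_i$, a call to $T_j$ needs two products with $A$ or $A^\top$.
Lemma~\ref{lemMat} thus gives
\[
\PP\big(\text{success, and }T_j\text{ is called at most }c_0m/2\text{ times}\big)
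\le1/50 .
\]
If the method always made at most $c_0mn/4$ calls, at least $n/2$ operators would
be called at most $c_0m/2$ times. Summing over $j$ would give
$\PP(\text{success})\le1/25$, a contradiction.
\end{proof}

Compare this with the case in which the affine operators $T_i$ are gradients.
Function values can then be computed from forward calls, up to additive constants.
One epoch redistributes the constant terms equally, after which
$\|T_iz\|\le2LR$ on $RB$. Since $\|\nabla F\|^2\le2nL(F-\min F)$,
Theorem~\ref{thmUpper} reaches the residual in Theorem~\ref{thmMono} with
$\tilde O(n\sqrt d)+\poly(d,\log n)$ calls. So, for large $n$ and forward steps,
problem \eqref{mono} needs more epochs than problem \eqref{opt} by a factor of
$\sqrt d$, up to logarithms.

\end{document}
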